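\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }
{\hfill \ \rule{0.5em}{0.5em}\medskip}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\title{Nonbinary codes of distance 6 and 8 and collinear triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the largest size $A_q(n,d)$ of a code of length $n$ and distance $d$ over a fixed alphabet of size $q$, where $d\in\{6,8\}$. For every $q$, it is shown that $A_q(n,6)\geq q^n/n^{5/2+o(1)}$ and $A_q(n,8)\geq q^n/n^{9/2+o(1)}$. The best exponents previously known for general alphabets were $3$, due to Dumer in 1995, and $5$, due recently to Yekhanin. In particular, the exponent $d-3$, which is optimal for $d\in\{4,5\}$, is not optimal at distance $6$ or $8$ for any alphabet. We use parity checks from the theory of rank-metric codes to force every short dependence onto an affine line. We then remove all collinear triples at a negligible cost, working modulo a prime in which algebraic numbers of small height behave like real numbers.
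\end{abstract}

\section{Introduction}

Let $Q$ be a set with $q\geq 2$ elements. A \emph{$q$-ary code of length $n$} is a subset of $Q^n$. It has \emph{distance} at least $d$ if any two of its elements differ in at least $d$ coordinates, and $A_q(n,d)$ denotes the largest size of such a code. When $q$ is a prime power and the code is a subspace of $\F_q^n$, the code is called \emph{linear} and its codimension is called its \emph{redundancy}.

A basic problem in coding theory is to estimate $A_q(n,d)$ when $q$ and $d$ are fixed and $n$ grows. In this range the best codes have polynomially small density in $Q^n$, so the first quantity to determine is the \emph{redundancy coefficient}
\[
c(q,d)=\limsup_{n\to\infty}\frac{n-\log_q A_q(n,d)}{\log_q n}.
\]
The sphere-packing bound and the BCH codes (see \cite{MS}) give
\begin{equation}\label{eq:classical}
\left\lfloor \frac{d-1}{2}\right\rfloor\leq c(q,d)\leq \left\lceil \frac{(d-2)(q-1)}{q}\right\rceil ,
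\end{equation}
where the upper bound is for prime powers $q$. The two sides agree when $q=2$. Once $q\geq d$, however, the right-hand side is $d-2$, which is also what Varshamov's greedy argument gives.

Few improvements are known that hold for all alphabets. In 1995, Dumer \cite{Dumer} proved that $c(q,5)\leq 7/3$ and $c(q,6)\leq 3$. In 2004, Yekhanin and Dumer \cite{YD} proved that $c(q,d)\leq d-3+\frac{1}{d-2}$. They showed that the words of smallest weight in a suitable BCH code are supported on affine lines, and they removed these words with one short additional check. Very recently, Yekhanin \cite{Yekhanin} replaced that check by a geometric restriction, based on real lifts of the offending configurations, and obtained
\begin{equation}\label{eq:yekhanin}
c(q,d)\leq d-3\qquad\mbox{for all $q\geq 2$ and $d\geq 4$.}
\end{equation}
Comparing with \eqref{eq:classical}, this determines $c(q,4)=1$ and $c(q,5)=2$.

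The first open case is therefore $d=6$, and here \eqref{eq:yekhanin} only recovers Dumer's bound. Better results are known for very small alphabets, namely $c(3,6)\leq 5/2$ and $c(4,6)\leq 17/6$ (see the survey in \cite{YD}), and \eqref{eq:classical} gives $c(3,8)\leq 4$. For large alphabets it has remained open, to our knowledge, whether Dumer's coefficient $3$ can be lowered, and more generally whether \eqref{eq:yekhanin} can be improved at any distance.

\subsection{Our results}

We answer both questions affirmatively. The proof has two independent parts.

\begin{itemize}
\item We index the coordinates of a code by points of $\F_p^D$ and give about $5D/2$ parity checks for which every nonzero word of weight at most $5$ is supported on an affine line. With about $9D/2$ checks, every nonzero word of weight at most $7$ has three collinear points in its support (Proposition \ref{prop:distance}).
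\item We show that, for suitable primes $p$, one can keep $p^{(1-\epsilon)D}$ of the coordinates with no three collinear (Proposition \ref{prop:caps}).
\end{itemize}

\begin{theorem}\label{thm:main}
Let $q\geq 2$ be a fixed integer. As $n\to\infty$,
\begin{enumerate}[(a)]
\item $A_q(n,6)\geq q^n/n^{5/2+o(1)}$, and
\item $A_q(n,8)\geq q^n/n^{9/2+o(1)}$.
\end{enumerate}
Equivalently, $c(q,6)\leq 5/2$ and $c(q,8)\leq 9/2$.
\end{theorem}

Both bounds improve on those quoted above for every $q\geq 4$. We deduce Theorem \ref{thm:main} from a statement about linear codes over large prime fields.

\begin{theorem}\label{thm:linear}
For every $\epsilon>0$ there are infinitely many primes $p$ with the following property. For all sufficiently large $n$, there is
\begin{enumerate}[(a)]
\item a linear code in $\F_p^n$ with distance at least $6$ and redundancy at most $(5/2+\epsilon)\log_p n$, and
\item a linear code in $\F_p^n$ with distance at least $8$ and redundancy at most $(9/2+\epsilon)\log_p n$.
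\end{enumerate}
\end{theorem}

We do not determine $c(q,6)$ or $c(q,8)$. The lower bounds from \eqref{eq:classical} are $2$ and $3$, so at distance $6$ Theorem \ref{thm:main} closes half of the gap for large alphabets.

In Section \ref{sec:setup} we translate the problem into one about linear equations. Section \ref{sec:caps} constructs large sets with no three collinear points. In Section \ref{sec:codes} we define the codes and prove Theorems \ref{thm:main} and \ref{thm:linear}. Section \ref{sec:conclusion} discusses what is left open.

\section{Parity checks and linear equations}\label{sec:setup}

Throughout the paper $p$ is a prime. Lines, planes and affine spans are taken over $\F_p$, including when the ambient space is an extension field of $\F_p$.

\subsection{Codewords and corresponding equations}

\begin{definition}
Let $X$ be a finite set and let $\phi$ be a map from $X$ to a vector space over $\F_p$. A \emph{relation of length $\ell\geq 1$} for $\phi$ on $X$ is an equation
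\begin{equation}\label{eq:relation}
c_1\phi(x_1)+c_2\phi(x_2)+\dots+c_\ell\phi(x_\ell)=0
\end{equation}
in which $x_1,\dots,x_\ell\in X$ are distinct and $c_1,\dots,c_\ell\in\F_p$ are nonzero.
\end{definition}

The next proposition is standard. Its second assertion lets us choose $p$ freely, as long as $p\geq q$.

\begin{proposition}\label{prop:folklore}
Suppose $|X|=n$ and $\phi:X\to\F_p^r$ has no relation of length less than $d$. Then there is a linear code in $\F_p^n$ with distance at least $d$ and redundancy at most $r$. Moreover, the existence of such a code implies that $A_q(n,d)\geq q^n/p^r$ for every $q\leq p$.
\end{proposition}

\begin{proof}
Let $\mathcal{C}$ be the null space of the matrix with columns $\phi(x)$, $x\in X$. A word of weight $\ell\geq 1$ in $\mathcal{C}$ is a relation of length $\ell$, which proves the first assertion. Now let $Q\subseteq\F_p$ have size $q$. There are at most $p^r$ cosets of $\mathcal{C}$, each has distance at least $d$, and one of them contains at least $q^n/p^r$ elements of $Q^n$.
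\end{proof}

\subsection{Collinear triples and trivial solutions}

A subset of $\F_p^D$ is a \emph{cap} if no three of its points lie on an affine line. Three distinct points $x,y,z$ are collinear exactly when
\begin{equation}\label{eq:theta}
z=\theta x+(1-\theta)y
\end{equation}
for some $\theta\in\F_p\setminus\{0,1\}$. For such a $\theta$, if two of the points in a solution to \eqref{eq:theta} are equal then all three are, and we call the solution \emph{trivial}. A set is \emph{$\theta$-free} if it contains only trivial solutions to \eqref{eq:theta}. Subsets and translates of $\theta$-free sets are $\theta$-free, and a cap is a set that is $\theta$-free for all $p-2$ values of $\theta$.

\begin{proposition}\label{prop:caps}
For every $\eta>0$ there are infinitely many primes $p$ such that, for all sufficiently large $D$, there is a cap in $\F_p^D$ with at least $p^{(1-\eta)D}$ points.
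\end{proposition}

Behrend's sphere construction \cite{Behrend} handles \eqref{eq:theta} when $\theta$ is a fraction with small numerator and denominator. There are two further difficulties in Proposition \ref{prop:caps}. Most values of $\theta$ are not of this form, and the number of equations grows with $p$, so we cannot pay for each of them separately.

\section{Avoiding collinear triples}\label{sec:caps}

\subsection{Tools from number theory}

We first describe what is needed in order to run Behrend's argument for a given $\theta$.

\begin{definition}\label{def:model}
Let $\epsilon>0$ and $\theta\in\F_p\setminus\{0,1\}$. An \emph{$\epsilon$-model} for $\theta$ consists of a set $V\subseteq\F_p$ with $|V|\geq 2$, an injection $\rho:V\to\R$, and a real number $\tau\notin\{0,1\}$ such that
\begin{enumerate}[(i)]
\item the set $E=\{\theta x+(1-\theta)y-z : x,y,z\in V\}$ has size at most $|V|^{1+\epsilon}$, and
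\item if $x,y,z\in V$ satisfy \eqref{eq:theta}, then $\rho(z)=\tau\rho(x)+(1-\tau)\rho(y)$.
\end{enumerate}
\end{definition}

The values of $\theta$ that cause trouble are those, such as a square root of $-1$, that satisfy a small integer polynomial with no real root. We choose $p$ so that $\F_p$ has no such elements. Haymaker, Tait, and Timmons \cite{HTT} chose primes for a similar purpose, using quadratic reciprocity to keep out of $\F_p$ the square roots that a Behrend set could not handle. Our polynomials have arbitrary degree, so we use the following consequence of the Chebotarev Density Theorem (see \cite{SL}).

\begin{theorem}\label{thm:chebotarev}
Let $\mathcal{P}$ be a finite set of nonconstant irreducible polynomials in $\Z[T]$, let $F\subseteq\mathbb{C}$ be the splitting field of their product, and let $\sigma\in\mathrm{Gal}(F/\mathbb{Q})$. There are infinitely many primes $p$ such that, for every $P\in\mathcal{P}$, the number of roots of $P$ in $\F_p$ equals the number of roots of $P$ in $F$ that are fixed by $\sigma$.
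\end{theorem}

\begin{lemma}\label{lem:models}
For every $\epsilon>0$ there are infinitely many primes $p$ such that every $\theta\in\F_p\setminus\{0,1\}$ has an $\epsilon$-model.
\end{lemma}

\begin{proof}
Write $\mathcal{V}(e,M)$ for the set of integer polynomials of degree less than $e$ with coefficients in $\{0,1,\dots,M-1\}$. Write $\mathcal{B}(e,M)$ for the set of integer polynomials of degree less than $e$ whose coefficients have absolute value less than $M$. Both sets contain the zero polynomial, and
\[
|\mathcal{V}(e,M)|=M^e,\qquad |\mathcal{B}(e,M)|\leq (2M)^e.
\]

We make several choices that depend only on $\epsilon$. Fix an integer $e\geq 2/\epsilon$, and then an integer $M\geq 2$ large enough that
\[
(4M)^{e+1}\leq M^{(1+\epsilon)e}.
\]
Let $\mathcal{P}$ be the finite set of nonconstant irreducible factors in $\Z[T]$ of the nonzero members of $\mathcal{B}(e+1,2M)$. For $P\in\mathcal{P}$, let $r_P$ be its degree and let $H_P$ be the largest absolute value of a coefficient. Fix an integer $M_P\geq 2$ with $6H_P\leq M_P^{\epsilon}$. Each nonzero $R\in\mathcal{B}(r_P,3H_PM_P)$ is coprime to $P$ over $\mathbb{Q}$, so the ideal $(P,R)$ of $\Z[T]$ contains a nonzero integer $N_{P,R}$.

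Apply Theorem \ref{thm:chebotarev} with $\sigma$ equal to complex conjugation. After discarding finitely many primes, we are left with infinitely many $p>2M$ such that
\begin{itemize}
\item every $P\in\mathcal{P}$ with a root in $\F_p$ has a real root, and
\item $p$ divides none of the integers $N_{P,R}$ and none of the leading coefficients of the members of $\mathcal{P}$.
\end{itemize}
Fix such a prime, and let $\theta\in\F_p\setminus\{0,1\}$. For polynomials $f,g,h$ put
\[
G_{f,g,h}=Tf+(1-T)g-h=T(f-g)+(g-h).
\]

\medskip\noindent\textbf{Case 1:} $\theta$ is not a root of any $P\in\mathcal{P}$.

\smallskip
A nonzero member of $\mathcal{B}(e+1,2M)$ is a product of members of $\mathcal{P}$ and a nonzero integer of absolute value less than $p$, so it does not vanish at $\theta$. In particular, $f\mapsto f(\theta)$ is injective on $\mathcal{V}(e,M)$. Let $V$ be its image, let $\tau$ be any transcendental real number, and define the injection $\rho$ by $\rho(f(\theta))=f(\tau)$.

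If $f,g,h\in\mathcal{V}(e,M)$, then $G_{f,g,h}\in\mathcal{B}(e+1,2M)$. Hence $|E|\leq(4M)^{e+1}\leq|V|^{1+\epsilon}$, which is (i). If $G_{f,g,h}(\theta)=0$, then $G_{f,g,h}$ is the zero polynomial and so $G_{f,g,h}(\tau)=0$. This is (ii).

\medskip\noindent\textbf{Case 2:} $P(\theta)=0$ for some $P\in\mathcal{P}$.

\smallskip
Let $\tau$ be a real root of $P$. If $\tau$ were $0$ or $1$, then $P$ would be $\pm T$ or $\pm(T-1)$, contrary to $\theta\notin\{0,1\}$. Write $r=r_P$ and $\mathcal{B}=\mathcal{B}(r,3H_PM_P)$. No nonzero $R\in\mathcal{B}$ vanishes at $\theta$, since $p\nmid N_{P,R}$, and none vanishes at $\tau$, since $\tau$ has degree $r$. Therefore
\[
V=\{f(\theta):f\in\mathcal{V}(r,M_P)\}
\]
has $M_P^r$ elements, and $\rho(f(\theta))=f(\tau)$ defines an injection from $V$ to $\R$.

Let $f,g,h\in\mathcal{V}(r,M_P)$ and $G=G_{f,g,h}$. Let $a$ and $b$ be the coefficients of $T^r$ in $P$ and $G$ respectively, and put $\widetilde G=aG-bP$. Since $|b|<M_P$ and the coefficients of $G$ have absolute value less than $2M_P$, we have $\widetilde G\in\mathcal{B}$. Also
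\[
\widetilde G(\theta)=aG(\theta)\quad\mbox{and}\quad \widetilde G(\tau)=aG(\tau).
\]
As $p\nmid a$, the first identity gives $|E|\leq|\mathcal{B}|\leq(6H_PM_P)^r\leq|V|^{1+\epsilon}$, which is (i). If $G(\theta)=0$, then $\widetilde G$ is the zero polynomial, and the second identity gives $G(\tau)=0$. This is (ii).
\end{proof}

\subsection{Avoiding one equation}

The set $V$ in a model may be a very small part of $\F_p$. Condition (i) makes up for this, because it allows a power of $V$ to be projected into a space of almost the same size without creating solutions. The projection step is in the spirit of Ruzsa's modelling lemma \cite{RuzsaModel}, and the sphere is Behrend's \cite{Behrend}.

\begin{lemma}\label{lem:one equation}
Suppose that $\theta\in\F_p\setminus\{0,1\}$ has an $\epsilon$-model. Then for all sufficiently large $h$, the space $\F_p^h$ can be partitioned into at most $p^{\epsilon h}$ sets that are $\theta$-free.
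\end{lemma}

\begin{proof}
Let $V$, $\rho$, $\tau$ and $E$ be as in Definition \ref{def:model}. Taking $x=y$ in the definition of $E$ shows that $V-V\subseteq E$. In particular $0\in E$ and $|E|\geq 2$. Let $s$ be the largest integer with $|E|^s\leq p^h$. Then $s=O(h)$ and
\[
|V|^s\geq |E|^{s/(1+\epsilon)}\geq p^{(h-1)/(1+\epsilon)}.
\]

Extend $\rho$ coordinatewise to an injection $V^s\to\R^s$. The Euclidean norm $\|\rho(x)\|$ depends only on how often each element of $V$ occurs in $x$. Thus it is constant on some $B\subseteq V^s$ with
\[
|B|\geq \frac{|V|^s}{(s+1)^{|V|}}\geq p^{h/(1+\epsilon)-o(h)}.
\]
If $x,y,z\in B$ satisfy \eqref{eq:theta}, then (ii) gives
\[
\|\rho(z)\|^2=\tau\|\rho(x)\|^2+(1-\tau)\|\rho(y)\|^2-\tau(1-\tau)\|\rho(x)-\rho(y)\|^2 .
\]
The first three norms are equal and $\tau(1-\tau)\neq0$, so $x=y$. Hence $B$ is $\theta$-free.

A uniformly random linear map $\F_p^s\to\F_p^h$ sends a given nonzero vector to $0$ with probability $p^{-h}$. There are fewer than $p^h$ nonzero vectors in $E^s$, so some linear map $\pi$ sends none of them to $0$. Since $B-B\subseteq E^s$, the map $\pi$ is injective on $B$. If $x,y,z\in B$ and their images satisfy \eqref{eq:theta}, then $\theta x+(1-\theta)y-z$ lies in $E^s\cap\ker\pi=\{0\}$, and so $x=y=z$. Therefore $\pi(B)$ is a $\theta$-free subset of $\F_p^h$ of size $|B|$.

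Finally, take $m=\lfloor p^h\ln(p^h)/|B|\rfloor+1$ independent uniformly random translates of $\pi(B)$. The expected number of uncovered points is at most $p^h\exp(-m|B|/p^h)<1$, so some $m$ translates cover $\F_p^h$. We have $m\leq p^{\epsilon h/(1+\epsilon)+o(h)}$, which is at most $p^{\epsilon h}$ for large $h$. Assigning each point to one translate that contains it gives the partition.
\end{proof}

\subsection{Avoiding all equations at once}

The common refinement of the $p-2$ partitions from Lemma \ref{lem:one equation} could have $p^{(p-2)\epsilon h}$ parts, which is useless because $p$ is much larger than $1/\epsilon$. Instead we use an idea of Gargano, K\"orner, and Vaccaro \cite{GKV} from their work on the capacity of a family of graphs. Words are divided into blocks, the constraints on nearby blocks are tied together, and each constraint is read off at an extreme block where the words differ. We arrange the blocks in a square grid, so that each equation has its own extreme direction.

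\begin{lemma}\label{lem:all equations}
Let $N=3p^2$. Suppose that for every $\theta\in\F_p\setminus\{0,1\}$, the space $\F_p^h$ can be partitioned into at most $m$ sets that are $\theta$-free. Then $\F_p^{hN^2}$ contains a cap with at least $(p^h/m^2)^{N^2}$ points.
\end{lemma}

\begin{proof}
List the elements of $\F_p\setminus\{0,1\}$ as $\theta_1,\dots,\theta_{p-2}$. For each $j$, choose a map $\chi_j:\F_p^h\to\Z/m\Z$ whose fibers are $\theta_j$-free, and put $w_j=(j,j^2)\in\Z^2$. Let $I=\{1,\dots,N\}^2$, and write the elements of $\F_p^{hN^2}$ as arrays $x=(x_i)_{i\in I}$ with $x_i\in\F_p^h$. For $u\in\Z^2$ define
\[
\Phi_u(x)=\sum_{j\,:\,u-w_j\in I}\chi_j(x_{u-w_j})\in\Z/m\Z .
\]
The sum is nonempty for at most $(N+p)(N+p^2)\leq 2N^2$ values of $u$. Hence there is a set $X\subseteq \F_p^{hN^2}$ of size at least $p^{hN^2}/m^{2N^2}$ on which every $\Phi_u$ is constant. We claim that $X$ is a cap.

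Suppose that $x,y,z\in X$ are distinct and satisfy \eqref{eq:theta} with $\theta=\theta_k$. Let $I'$ be the nonempty set of $i\in I$ for which $x_i,y_i,z_i$ are not all equal. The linear function $\lambda(a,b)=2ka-b$ satisfies $\lambda(w_j)=k^2-(j-k)^2$. Choose $i\in I'$ with $\lambda(i)$ as large as possible, and let $u=i+w_k$. For $j\neq k$,
\[
\lambda(u-w_j)=\lambda(i)+(j-k)^2>\lambda(i),
\]
and so $u-w_j\notin I'$. Thus the terms with $j\neq k$ are the same in $\Phi_u(x)$, $\Phi_u(y)$ and $\Phi_u(z)$. These three sums are equal, and it follows that
\[
\chi_k(x_i)=\chi_k(y_i)=\chi_k(z_i).
\]
But then $x_i,y_i,z_i$ form a nontrivial solution to \eqref{eq:theta} in a $\theta_k$-free set, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:caps}}

We may assume that $\eta<1$. Put $\epsilon=\eta/3$, let $p$ be any of the primes from Lemma \ref{lem:models}, and let $N=3p^2$. Given $D$, let $h=\lfloor D/N^2\rfloor$. When $D$ is large, Lemma \ref{lem:one equation} applies to each of the finitely many values of $\theta$, so the hypothesis of Lemma \ref{lem:all equations} holds with $m=\lfloor p^{\epsilon h}\rfloor$. We obtain a cap in $\F_p^{hN^2}\subseteq\F_p^D$ of size at least
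\[
p^{(1-2\epsilon)hN^2}\geq p^{(1-2\epsilon)(D-N^2)}.
\]
This is at least $p^{(1-\eta)D}$ for all sufficiently large $D$. \hfill\rule{0.5em}{0.5em}

\section{Distance 6 and 8}\label{sec:codes}

Our strategy is to let polynomial checks reduce every short relation to a collinear one, and then to exclude collinear points by restricting the set of coordinates. This two-step approach goes back to Ruzsa's treatment of equations in four variables \cite[Theorem 7.3]{Ruzsa}, and the reduction to lines is also the basis of \cite{YD} and \cite{Yekhanin}. Dumer's code of distance $6$ \cite{Dumer} has about $5D/2$ checks, as ours does, but it has only about $p^{5D/6}$ coordinates.

\subsection{Tools from coding theory}

The quadratic checks below are of the kind used to construct rank-metric codes of alternating and symmetric matrices by Delsarte and Goethals \cite{DG} and by Schmidt \cite{Schmidt}. Their advantage is that the checks $x^{1+p^j}$ and $x^{1+p^{D-j}}$ are conjugate, so that imposing one of them gives both. We include the short rank argument that we need.

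Let $w\geq 3$ and $D>w$ be integers with $D-w$ odd, and let $K=\F_{p^D}$. The set
\[
J=\{j\in\Z:|2j-D|\leq w-3\}
\]
consists of $w-2$ consecutive positive integers and is preserved by $j\mapsto D-j$. For $x\in K$ define
\[
\phi_w(x)=\Big(1,\ x,\ \big(x^{1+p^j}\big)_{j\in J,\ j\leq D/2}\Big).
\]
The first entry lies in $\F_p$. If $D/2\in J$, then the entry $x^{1+p^{D/2}}$ lies in the subfield $\F_{p^{D/2}}$. Consequently $\phi_w$ takes values in an $\F_p$-space of dimension
\begin{equation}\label{eq:dimension}
1+D+\frac{(w-2)D}{2}=1+\frac{wD}{2}.
\end{equation}

\begin{lemma}\label{lem:rank}
Suppose that \eqref{eq:relation} is a relation of length $\ell\leq w$ for $\phi_w$ on $K$. Then
\begin{equation}\label{eq:moments}
\sum_{i=1}^{\ell}c_if(x_i)g(x_i)=0\qquad\mbox{for all $\F_p$-affine maps $f,g:K\to\F_p$.}
\end{equation}
If the affine span of $x_1,\dots,x_\ell$ has dimension $\delta$, then $\delta\geq1$ and $\ell\geq 2\delta+2$.
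\end{lemma}

\begin{proof}
Give $K^\ell$ the nondegenerate symmetric bilinear form $\langle u,v\rangle=\sum_i c_iu_iv_i$. Let $\mathbf{1}$ be the all-ones vector, and for $j\geq0$ let
\[
\mathbf{v}_j=\big(x_1^{p^j},\dots,x_\ell^{p^j}\big),\qquad S_j=\langle \mathbf{v}_0,\mathbf{v}_j\rangle=\sum_{i=1}^{\ell} c_ix_i^{1+p^j}.
\]
The sequence $S_j$ has period $D$. Since the $c_i$ lie in $\F_p$,
\begin{equation}\label{eq:gram}
\langle \mathbf{v}_a,\mathbf{v}_b\rangle=S_{b-a}^{\,p^a}\qquad\mbox{whenever $0\leq a\leq b$.}
\end{equation}

The first entry of the relation says that $\langle\mathbf{1},\mathbf{1}\rangle=\sum_ic_i=0$. In particular $\ell\geq2$, and so $\delta\geq 1$. The second entry, raised to the power $p^j$, says that $\langle\mathbf{1},\mathbf{v}_j\rangle=0$. Thus every $\mathbf{v}_j$ lies in the hyperplane $\mathbf{1}^\perp$. This hyperplane contains $\mathbf{1}$, so the restriction of the form to it has rank at most $\ell-2\leq w-2$.

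The remaining entries say that $S_j=0$ for all $j\in J$ with $j\leq D/2$. Because $S_{D-j}=S_j^{\,p^{D-j}}$, we have $S_j=0$ for all $j\in J$. Suppose that the sequence is not identically zero, and let $j$ be the smallest integer greater than $\max J$ with $S_j\neq0$. Then
\[
S_{j-1}=S_{j-2}=\dots=S_{j-(w-2)}=0.
\]
By \eqref{eq:gram}, the matrix
\[
\big(\langle \mathbf{v}_a,\mathbf{v}_{j+b}\rangle\big)_{0\leq a,b\leq w-2}=\big(S_{j+b-a}^{\,p^a}\big)_{0\leq a,b\leq w-2}
\]
is upper triangular with nonzero diagonal. It has rank $w-1$, which contradicts the previous paragraph. Hence every $S_j$ is zero, and the form vanishes identically on the $K$-span of $\mathbf{1},\mathbf{v}_0,\dots,\mathbf{v}_{D-1}$.

Every affine map $f:K\to\F_p$ can be written using the trace as
\[
f(x)=\gamma+\sum_{j=0}^{D-1}\beta^{p^j}x^{p^j}
\]
with $\gamma\in\F_p$ and $\beta\in K$. The vector $(f(x_1),\dots,f(x_\ell))$ therefore lies in this $K$-span, and \eqref{eq:moments} follows. As $f$ varies, these vectors form a subspace $U$ of $\F_p^\ell$ of dimension $\delta+1$. The form is nondegenerate on $\F_p^\ell$ and $U\subseteq U^\perp$, so $\delta+1\leq \ell-(\delta+1)$.
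\end{proof}

\subsection{Codes from caps}

Let $p>3$, let $D\geq 12$ be a multiple of $6$, and let $K=\F_{p^D}$. For distance $6$ we use the map
\[
\phi_5(x)=\big(1,\ x,\ x^{1+p^{D/2-1}},\ x^{1+p^{D/2}}\big).
\]
For distance $8$ we add to $\phi_7$ a cubic check, which is computed in a different field. Let $L=\F_{p^{D+1}}$, fix any injective $\F_p$-linear map $\iota:K\to L$, and put
\[
\psi(x)=\big(\phi_7(x),\ \iota(x)^3\big).
\]
The reason for changing fields is that $D+1$ is coprime to $6$, so $L$ has no element of degree $2$ or $3$ over $\F_p$. By \eqref{eq:dimension}, the maps $\phi_5$ and $\psi$ take values in $\F_p$-spaces of dimensions $5D/2+1$ and $9D/2+2$.

\subsection{Proof of distance}

\begin{proposition}\label{prop:distance}
Let $X\subseteq K$ be a cap. Then $\phi_5$ has no relation of length at most $5$ on $X$, and $\psi$ has no relation of length at most $7$ on $X$.
\end{proposition}

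\begin{proof}
Suppose that \eqref{eq:relation} is such a relation, and let $\delta$ be the dimension of the affine span of $x_1,\dots,x_\ell$. A relation for $\psi$ is also a relation for $\phi_7$, so Lemma \ref{lem:rank} applies to both maps. It gives $\delta=1$ for $\phi_5$, and $\delta\in\{1,2\}$ for $\psi$.

\medskip\noindent\emph{No relation spans a line:} If $\delta=1$, then $\ell\geq4$ by Lemma \ref{lem:rank}. So $X$ has four collinear points, which is impossible.

\medskip\noindent\emph{No relation spans a plane:} Suppose that $\delta=2$, so that the map is $\psi$ and $\ell\in\{6,7\}$. Write
\[
x_i=x_1+s_iu+t_iv,
\]
where $u,v\in K$ are linearly independent over $\F_p$ and $s_i,t_i\in\F_p$. The coordinates $s$ and $t$ on this plane extend to affine maps from $K$ to $\F_p$. By \eqref{eq:moments},
\begin{equation}\label{eq:annihilate}
\sum_{i=1}^{\ell}c_iF(s_i,t_i)=0
\end{equation}
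for every polynomial $F$ over $\F_p$ of degree at most $2$.

Now expand $\iota(x_i)^3=(\iota(x_1)+s_i\iota(u)+t_i\iota(v))^3$ in the last entry of the relation. By \eqref{eq:annihilate}, only the terms of degree $3$ in $s_i$ and $t_i$ survive. Dividing by $\iota(v)^3$, we get
\[
\sum_{j=0}^{3}\binom{3}{j}\Big(\sum_{i=1}^{\ell}c_is_i^jt_i^{3-j}\Big)\alpha^j=0,\qquad\mbox{where }\alpha=\frac{\iota(u)}{\iota(v)}\in L.
\]
Since $u$ and $v$ are independent, $\alpha\notin\F_p$. The degree of $\alpha$ over $\F_p$ divides $D+1$, so it is at least $5$, and $1,\alpha,\alpha^2,\alpha^3$ are linearly independent over $\F_p$. As $p>3$, each of the four inner sums is zero. Thus \eqref{eq:annihilate} holds for every $F$ of degree at most $3$.

Let $F$ be the product of affine equations for the three lines through the pairs $\{x_2,x_3\}$, $\{x_4,x_5\}$ and $\{x_{\ell-1},x_\ell\}$. These lines cover $x_2,\dots,x_\ell$. None of them contains $x_1$, because $X$ is a cap. Hence \eqref{eq:annihilate} reads $c_1F(s_1,t_1)=0$ with both factors nonzero, a contradiction.
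\end{proof}

\begin{remark}
The need for Proposition \ref{prop:caps} can be seen at distance $6$. Fix nonzero $c_1,\dots,c_5\in\F_p$ with sum zero. Collinear points $x_i=x+s_iu$ satisfy $\sum_i c_i\phi_5(x_i)=0$ whenever $\sum_ic_is_i=\sum_ic_is_i^2=0$. Up to translation and scaling, the nonconstant solutions $(s_1,\dots,s_5)$ are the $p+1$ points of a conic. So even when the $c_i$ are small fixed integers, the list of configurations to be avoided grows with $p$.
\end{remark}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:linear}}

Let $\epsilon>0$, and choose $\eta\in(0,1)$ so that
\[
\frac{5/2}{1-\eta}<\frac52+\epsilon\qquad\mbox{and}\qquad\frac{9/2}{1-\eta}<\frac92+\epsilon.
\]
Let $p>3$ be any of the primes given by Proposition \ref{prop:caps} for this $\eta$. Given $n$, let $D$ be the smallest multiple of $6$ with $p^{(1-\eta)D}\geq n$. Then
\[
D\leq\frac{\log_pn}{1-\eta}+6.
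\]
If $n$ is large, then Proposition \ref{prop:caps} gives a cap in $K\cong\F_p^D$ with at least $n$ points. Let $X$ consist of $n$ of them. By Propositions \ref{prop:distance} and \ref{prop:folklore}, there are linear codes in $\F_p^n$ with distances at least $6$ and $8$ whose redundancies are at most
\[
\frac{5D}{2}+1\leq\Big(\frac52+\epsilon\Big)\log_pn\qquad\mbox{and}\qquad\frac{9D}{2}+2\leq\Big(\frac92+\epsilon\Big)\log_pn
\]
respectively, where the inequalities hold for all large $n$. This proves Theorem \ref{thm:linear}.

Now fix $q$. Infinitely many primes are available, so we may take $p\geq q$. The second assertion of Proposition \ref{prop:folklore} gives
\[
A_q(n,6)\geq\frac{q^n}{n^{5/2+\epsilon}}\qquad\mbox{and}\qquad A_q(n,8)\geq\frac{q^n}{n^{9/2+\epsilon}}
\]
for all large $n$. Since $\epsilon$ was arbitrary, Theorem \ref{thm:main} follows. \hfill\rule{0.5em}{0.5em}

\section{Conclusion}\label{sec:conclusion}

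We have shown that for every alphabet,
\[
2\leq c(q,6)\leq\frac52\qquad\mbox{and}\qquad 3\leq c(q,8)\leq\frac92.
\]
The exact values remain open for every $q\geq3$. In the linear case, Haymaker, Tait, and Timmons \cite{HTT} proved that for odd prime powers $q\geq7$ the redundancy at distance $6$ exceeds $2\log_qn$ by an amount tending to infinity, but this does not decide the coefficient.

\begin{question}
Is $c(q,6)=2$ for every $q$?
\end{question}

We do not improve \eqref{eq:yekhanin} at distance $7$ or at any distance greater than $8$. At distance $7$, Lemma \ref{lem:rank} isolates a geometric problem. For odd $D$ the map $\phi_6$ uses $3D+1$ checks. Any relation of length at most $6$ for $\phi_6$ on a cap involves six coplanar points, and \eqref{eq:moments} shows that these points lie on a conic. Thus, if for all large $D$ there are caps in $\F_p^D$ of size at least $p^{\alpha D}$ with no six points on a plane conic, then $c(q,7)\leq3/\alpha$ for all $q\leq p$.

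\begin{question}\label{q:conics}
Is there an $\alpha>3/4$ such that, for infinitely many primes $p$ and all sufficiently large $D$, there is a cap in $\F_p^D$ of size at least $p^{\alpha D}$ with no six points on a plane conic?
\end{question}

A positive answer would improve \eqref{eq:yekhanin} at distance $7$, and if $\alpha$ could be taken arbitrarily close to $1$ it would give $c(q,7)=3$. The construction in Section \ref{sec:caps} does not extend directly, since a sphere contains no lines but does contain circles.

\end{document}
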